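\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Wt}{\operatorname{Wt}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}

\begin{document}

\title{K-stability as geometric invariant theory\\ for the Frobenius trace}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
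To a polarized klt variety we attach a tensor, the trace of Frobenius on its reduction modulo a large prime. We prove that a Fano variety is K-stable if and only if these tensors are asymptotically stable in the sense of Mumford. For any polarization, divisorial stability is equivalent to their uniform stability, and hence on a manifold with finite automorphism group so is the existence of a constant scalar curvature K\"ahler metric. Singularities, which obstruct Chow stability, are no obstruction here.
\end{abstract}

\section{Introduction}

Yau proposed that the existence of a canonical K\"ahler metric should be equivalent to stability in the sense of geometric invariant theory \cite{Yau}. The condition that emerged, K-stability \cite{Tian,Don02}, imitates the Hilbert--Mumford criterion, but it is not defined as the stability of a vector in a representation, and the line bundle behind it need not be ample \cite{FR}. Its relation to metrics is now understood. By the work of Li \cite{Li} and Boucksom--Jonsson \cite{BJ2,BJ3}, a polarized manifold has a constant scalar curvature K\"ahler (cscK) metric and finite automorphism group exactly when it is \emph{divisorially stable}. Darvas--Zhang give a related criterion \cite{DZ}, Trusiani shows that uniform K-stability suffices \cite{Tru}, and Liu disproves the original, non-uniform, conjecture \cite{Liu}.

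The relation to invariant theory is less satisfactory. Donaldson proved that a cscK manifold with finite automorphism group is asymptotically Chow stable \cite{Don01}. This fails as soon as singularities are allowed. Mumford showed that a point of multiplicity greater than $(n+1)!$ makes an $n$-fold asymptotically Chow unstable \cite{Mum}, Odaka found K-stable orbifolds that are asymptotically Chow unstable \cite{Oda}, and Wang--Xu showed that asymptotic Chow stability does not compactify the moduli of canonically polarized varieties \cite{WX}. The stability of pairs \cite{Paul,DR} does detect the Mabuchi energy, but lies outside Mumford's theory.

In this paper we show that the difficulty disappears if the Chow point is replaced by another vector. Let $X$ be a complex projective klt variety, and let $L_0,L_1$ be ample $\mathbb Q$-divisors with
\[ L_1=L_0+K_X .\]
For divisible integers $k$ and $a$ put $V=H^0(kL_0)$ and $W=H^0(aL_1)$. Reduce modulo a prime $p$, let $q\equiv1 \bmod ak$ be a power of $p$, and set
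\[ N_0=\frac{q-1}{k},\qquad N_1=q-\frac{q-1}{a}. \]
Multiplying sections and applying the trace of Frobenius gives a linear map
\[ \Phi\colon \Sym^{N_1}W\otimes\Sym^{N_0}V\longrightarrow W^{(q)} \]
to the Frobenius twist of $W$. We call $\Phi$ the \emph{Frobenius point}. It is a vector in a rational representation of $SL(V)\times SL(W)$, and it determines the reduction of $X$ (Proposition \ref{determines}).

For an ample $\mathbb Q$-divisor $L$ we take $L_0=bL$. We say that $(X,L)$ is \emph{Frobenius stable} if, for every large integer $b$ and all sufficiently divisible $a$ and $k$, the Frobenius points of almost all reductions are stable in Mumford's sense (Definition \ref{defstable}).

\begin{theorem}\label{mainfano}
A klt Fano variety $X$ is K-stable if and only if $(X,-K_X)$ is Frobenius stable.
\end{theorem}

For a general polarization we also consider \emph{uniform} Frobenius stability, which asks for a lower bound on the normalized Hilbert--Mumford weights that is independent of the parameters.

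\begin{theorem}\label{maingeneral}
Let $(X,L)$ be a polarized klt variety.
\begin{enumerate}
\item $(X,L)$ is divisorially stable if and only if it is uniformly Frobenius stable. In particular, divisorial stability implies Frobenius stability.
\item If $(X,L)$ is Frobenius semistable then it is divisorially semistable, and hence K-semistable.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{maincor}
A polarized manifold $(X,L)$ has finite automorphism group and a cscK metric in $c_1(L)$ if and only if it is uniformly Frobenius stable. Every polarized klt variety with $L=K_X$ or with $K_X\equiv0$ is Frobenius stable.
\end{corollary}

So Donaldson's theorem holds for all klt varieties once the linearization is changed. There are three limitations. The tensor exists only in positive characteristic, although it detects a property of the complex variety. Outside the Fano case we do not know whether uniformity can be dropped from the equivalence. Finally, we do not treat continuous automorphism groups.\medskip

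Our starting point is an observation of Ross and Witt Nystr\"om \cite{RWN}: a test configuration is a curve of singularity types, and as such it does not depend on the polarization. One singularity datum $\sigma$ therefore gives a filtration, a geodesic ray and an energy slope $S_L(\sigma)$ for every $L$. We show that the Hilbert--Mumford weights of $\Phi$ are governed by
\begin{equation}\label{difference}
S_{L_1}(\sigma+A)-S_{L_0}(\sigma),
\end{equation}
where $\sigma+A$ is $\sigma$ shifted by the log discrepancy. This is a finite difference approximation to the slope of the Mabuchi energy.

The proof has two main steps. The first is that $S_L$ can be computed in a single degree, for all $\sigma$ at once, at the cost of an arbitrarily small multiple of $A$ (Theorem \ref{uniform}). The second is that the trace forces a filtration of $W$ to dominate the one defined by $\sigma+A$ (Proposition \ref{lower}).

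Several of the ideas have precedents. Approximating the Mabuchi energy with adjoint bundles goes back to Berndtsson \cite{Ber}, and \eqref{difference} is close to the quantized energy of \cite{DZ}. The first step adapts the Okounkov body and multiplier ideal estimates of Blum--Jonsson \cite{BlJ}. The second combines Hara's surjectivity theorem \cite{Hara} with an iteration modelled on the extremal property of the Narasimhan--Simha metric. The trace was used to prove semipositivity by Patakfalvi \cite{Pat}, and $F$-purity was used as a criterion for Chow stability by Okawa \cite{Ok}. Numerical Frobenius invariants of Fano varieties and klt singularities are studied in \cite{Pan,NV}, and the latter contains a criterion for K-semistability of Fano varieties by reduction modulo primes.\medskip

\noindent\textbf{Organization:} Section \ref{secmot} shows the mechanism in its simplest form, and Section \ref{secprelim} collects definitions and the results that we quote. The two main steps occupy Sections \ref{secfilt} and \ref{sectrace}. They are combined in Section \ref{secstab}, and the statements above are deduced in Section \ref{secK}.

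\section{Motivation from the canonical bundle}\label{secmot}

This section is not needed later. Suppose that $K_X$ is ample, and allow the degenerate choice $L_0=0$, so that $V$ plays no role and $W=H^0(aK_X)$. Assume that $\Phi\colon\Sym^{N_1}W\to W^{(q)}$ is surjective.

Take a one-parameter subgroup of $SL(W)$ along which $\Phi$ has a limit, and let $c$ be its least weight. The existence of the limit says that $q$ times the weight of a trace is at least the sum of the weights of the inputs. By surjectivity $qc\ge N_1c$. As $N_1<q$ this forces $c\ge0$, so the subgroup is trivial. Thus $\Phi$ is stable.

No multiplicities enter this argument. The singularities matter only through the surjectivity of the trace, which is controlled by log discrepancies. In the general case we run the same argument relative to a filtration of $V$.

\section{Preliminary material}\label{secprelim}

Throughout, $X$ is a complex projective klt variety of dimension $n\ge 1$ with a fixed canonical divisor.

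\subsection{Reduction and the trace}

Any finite collection of algebraic data is defined over a finitely generated subring $\Lambda\subset\mathbb C$. A \emph{reduction} is the base change along a homomorphism $\Lambda\to\overline{\mathbb F}_p$. A statement holds for \emph{almost all} reductions if it holds for all of them after inverting a nonzero element of $\Lambda$. By Chevalley's theorem this does not depend on $\Lambda$. We use the same letter for an object and its reduction.

For a normal variety in characteristic $p$, a Weil divisor $D$ and $q=p^e$, the iterated Cartier operator on rational top forms gives the trace
\[ \Tr\colon H^0(K+qD)\to H^0(K+D). \]
It is additive, and $\Tr(f^q\omega)=f\Tr(\omega)$. In local coordinates it sends $y^\alpha\,d\log y$ to $y^{\alpha/q}\,d\log y$ if $q$ divides the multi-index $\alpha$, and to zero otherwise.

\begin{theorem}[Hara]\label{hara}
Let $\cY$ be a complex projective manifold, and let $\cD$ be an ample $\mathbb Q$-divisor whose fractional part has simple normal crossing support. For almost all reductions and all $q$, the trace
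\[ H^0(K_\cY+\lceil q\cD\rceil)\to H^0(K_\cY+\lceil\cD\rceil)\]
is surjective.
\end{theorem}

This is \cite[\S\S3--4]{Hara}. Hara's criterion is applied in turn to each $p^j\cD$, and its two hypotheses follow from logarithmic Akizuki--Nakano vanishing and from Serre vanishing.

\subsection{The Frobenius point}

Let $L_1=L_0+K_X$ be as in the introduction. Choose $r\ge2$ such that $rL_0$ and $rL_1$ are very ample Cartier divisors, and let $a,k$ be multiples of $r$. The Weil divisor
\[ D:=aL_1-K_X=(a-1)L_1+L_0\]
satisfies $K_X+qD=N_1aL_1+N_0kL_0$. So a polynomial $P\in\Sym^{N_1}W\otimes\Sym^{N_0}V$ has a trace in $W$, and we set $\Phi(P):=\Tr(P)^q$. This is a linear map to the subspace $W^{(q)}\subset\Sym^qW$ of $q$-th powers.

A \emph{filtration} of $V$ is a function of the form $F(\sum c_js_j)=\min\{f_j:c_j\ne0\}$, for some \emph{adapted} basis $s_j$ and real \emph{weights} $f_j$. We write $\overline F$ and $\max F$ for the mean and the maximum of the weights, and call $F$ constant if they are all equal.

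\begin{definition}
Filtrations $F$ of $V$ and $G$ of $W$ are \emph{compatible} if
\[ q\,G\big(\Tr(w_1\cdots w_{N_1}s_1\cdots s_{N_0})\big)\ge\sum_iG(w_i)+\sum_jF(s_j) \]
for all $w_i\in W$ and $s_j\in V$. Their \emph{weight} is $\Wt(F,G):=\overline G/a-\overline F/k$.
\end{definition}

Compatibility is preserved by positive scaling. Both compatibility and the weight are preserved by $(F,G)\mapsto(F+kc,G+ac)$.

\begin{lemma}\label{HM}
The vector $\Phi$ is semistable if and only if $\Wt(F,G)\ge0$ for all compatible pairs with rational weights. It is stable if and only if $\Wt(F,G)>0$ for all such pairs in which $F$ and $G$ are not both constant.
\end{lemma}

\begin{proof}
In adapted bases each coefficient of $\Phi$ has a weight $qG(w)-\sum G(w_i)-\sum F(s_j)$. Compatibility says that the nonzero coefficients have nonnegative weight. Passing to $(F-\overline F,G-\overline G)$ gives a rational one-parameter subgroup of $SL(V)\times SL(W)$, and lowers all these weights by
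\[ (q-N_1)\overline G-N_0\overline F=(q-1)\Wt(F,G).\]
Conversely, suppose that $\overline F=\overline G=0$ and that all nonzero coefficients have weight at least $\omega$. Then $(F+\omega/N_0,G)$ is compatible, of weight $-\omega/(q-1)$. So the lemma is the Hilbert--Mumford criterion, which holds in all characteristics \cite{MFK}.
\end{proof}

We say that $\Phi$ has \emph{margin} $c\ge0$ if all compatible pairs with rational weights satisfy
\[ \Wt(F,G)\ge c\,(\max F-\overline F)/k. \]

\begin{definition}\label{defstable}
The pair $(L_0,L_1)$ is \emph{stable} (is \emph{semistable}, has \emph{margin} $c$) if $r$ can be chosen so that, for all positive multiples $a,k$ of $r$, the point $\Phi$ has that property for almost all reductions and all $q\equiv1\bmod ak$.

A polarized variety $(X,L)$ is \emph{Frobenius (semi)stable} if $(bL,bL+K_X)$ is (semi)stable for all large integers $b$. It is \emph{uniformly Frobenius stable} if these pairs are stable with margin $c/b$, where $c>0$ is independent of $b$.
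\end{definition}

The factor $1/b$ appears because $V$ consists of sections of $bkL$.

\begin{proposition}\label{determines}
Let $a\ge(n+2)r$, and suppose that $X\subset\mathbb P(W)\times\mathbb P(V)$ is cut out by forms of bidegree $(d,d)$. For almost all reductions, a form $P$ of this bidegree vanishes on $X$ if and only if $\Phi(PQ)=0$ for every form $Q$ of bidegree $(N_1-d,N_0-d)$.
\end{proposition}

\begin{proof}
One direction is clear. For the other let $\mathcal N=\cO((N_1-d)aL_1+(N_0-d)kL_0)$. Serre vanishing holds uniformly over $\Lambda$. So for large $p$ every section of $\mathcal N$ is a form $Q$, and the Frobenius pushforward of $\mathcal N$ is $0$-regular with respect to $rL_1$, hence globally generated. If $P|_X\ne0$ then $\Tr(P\,\cdot)$ is a nonzero map from this sheaf to $\cO(aL_1)$, so it is nonzero on some $Q$.
\end{proof}

\subsection{Singularity data and energy}

By a \emph{valuation} we mean either the trivial one or $c\ord_E$, where $c\in\mathbb Q_{>0}$ and $E$ is a prime divisor over $X$. Its log discrepancy is $A(v)$. Let $L$ be an ample $\mathbb Q$-divisor with $rL$ very ample, and put $R_m=H^0(mL)$. Degrees $m$ are always multiples of $r$.

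Fix a log resolution $\pi\colon Y\to X$. As $X$ is klt, $A_Y\le C_0A$ for some constant $C_0$. If $y$ is a closed point of the centre of $v$ on $Y$, Izumi's inequality gives
\begin{equation}\label{izumi}
v(s)\le C_0A(v)\mult_y(\pi^*s)\le\tau mA(v)\qquad\text{for }0\ne s\in R_m,
\end{equation}
with a constant $\tau=\tau(L)$. We may take $\tau(bL)=b\tau(L)$.

A \emph{singularity datum} $\sigma=(v_i,t_i)$ consists of finitely many distinct valuations $v_i$ and real numbers $t_i$. We write $A_i=A(v_i)$ and $\sigma+cA=(v_i,t_i+cA_i)$. For every $L$ the datum defines a multiplicative, linearly bounded filtration
\[ F_\sigma(s):=\min_i\{v_i(s)+mt_i\},\qquad s\in R_m. \]
Let $mS_{L,m}(\sigma)$ be its mean on $R_m$, and let $T_L(\sigma)$ be the supremum, which is also the limit, of $m^{-1}\max F_\sigma|_{R_m}$. We drop $L$ from the notation when it is clear. Put
\[ h_m(\sigma;x):=\dim\{s\in R_m:F_\sigma(s)\ge mx\}\big/\dim R_m .\]
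By Boucksom--Chen \cite{BC}, for $x<T(\sigma)$ these subspaces form a graded linear series containing an ample series, and $h_m(\sigma;x)\to h(\sigma;x):=|\Delta^x|/|\Delta|$. Here $\Delta^x\subset\Delta$ are the Okounkov bodies of the series and of $L$. Moreover $S_m(\sigma)$ converges to the mean $S(\sigma)$ over $\Delta$ of the concave transform $y\mapsto\sup\{x:y\in\Delta^x\}$.

Fix the $v_i$. Then $S$ is increasing in $t=(t_i)$ and commutes with adding a constant, so it is continuous, and the same holds for $T$. Multiplying sections shows that the concave transform at $(t+t')/2$ dominates the average of those at $t$ and $t'$. Hence $S$ is concave in $t$.

\begin{remark}
By \cite{RWN} the filtration $F_\sigma$ gives a weak geodesic ray, and $S_L(\sigma)$ is the slope along it of the normalized Aubin--Mabuchi energy \cite{DX}. Only the algebraic description is used below.
\end{remark}

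A \emph{divisorial measure} is a probability measure $\mu=\sum\mu_i\delta_{v_i}$ on finitely many valuations. Its entropy is $\Ent(\mu)=\sum\mu_iA_i$, and its energy is
\begin{equation}\label{energy}
\|\mu\|_L=\sup_t\Big\{S_L(v_i,t_i)-\sum\mu_it_i\Big\}.
\end{equation}
In \cite{BJ1,BJ2} the energy is defined as the supremum of $E(\varphi)-\int\varphi\,d\mu$ over the potentials $\varphi$ of ample test configurations. The two definitions agree. Indeed the filtration of $\varphi$ is dominated by $F_\sigma$ with $t_i=\varphi(v_i)$. Conversely the finitely generated approximants of $F_\sigma$ have $\varphi(v_i)\le t_i$ and $E(\varphi)\to S(\sigma)$.

Write $S_L(v)$ for $S_L(v,0)$. Since $S_L(\sigma)\le t_i+S_L(v_i)$ for each $i$, we have
\begin{equation}\label{convex}
\|\mu\|_L\le\sum\mu_iS_L(v_i)\le\tau\Ent(\mu).
\end{equation}

\begin{theorem}[Boucksom--Jonsson \cite{BJ1,BJ2}]\label{BJ}
The energy $\|\mu\|_L$ depends only on the numerical class of $L$, and is homogeneous of degree one in $L$. Moreover:
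\begin{enumerate}
\item If $E(\varphi_j)-\int\varphi_j\,d\mu\to\|\mu\|_L$, then $\|\mu\|_L\le n\liminf_j(\sup\varphi_j-E(\varphi_j))$.
\item The derivative $\nabla_K\|\mu\|_L$ in the direction $K_X$ exists, $|\nabla_K\|\mu\|_L|\le C\|\mu\|_L$, and
\[ \|\mu\|_{bL+K_X}-\|\mu\|_{bL}=\nabla_K\|\mu\|_L+o(1)\|\mu\|_L\quad\text{as }b\to\infty, \]
where $C$ and the $o(1)$ are uniform in $\mu$.
\end{enumerate}
\end{theorem}

Part (1) is the strong convergence of the Monge--Amp\`ere measures of $\varphi_j$ to $\mu$, together with $I-J\le nJ$. Taking $t_i=\varphi_j(v_i)$ gives a maximizing sequence $\sigma_j$ in \eqref{energy} with
\begin{equation}\label{maxseq}
\|\mu\|_L\le n\liminf_j\big(T_L(\sigma_j)-S_L(\sigma_j)\big).
\end{equation}

One calls $(X,L)$ \emph{divisorially stable} if there is a $c>0$ such that
\[ \Ent(\mu)+\nabla_K\|\mu\|_L\ge c\|\mu\|_L\quad\text{for all }\mu,\]
and \emph{divisorially semistable} if this holds with $c=0$. These conditions imply uniform K-stability and K-semistability respectively \cite{BJ2}.

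\section{Filtrations in a fixed degree}\label{secfilt}

We work over $\mathbb C$ with a fixed $L$. The goal of this section is the following comparison.

\begin{theorem}\label{uniform}
For every $\eta>0$ there is an $m_0$ such that, for all $m\ge m_0$ and all singularity data $\sigma$,
\[ S_m(\sigma)\le S(\sigma+\eta A)\qquad\text{and}\qquad S(\sigma)\le S_m(\sigma+\eta A). \]
\end{theorem}

We need two lemmas on the level sets. Fix a very ample divisor $H$ on $Y$ such that $B:=K_Y+(n+2)H$ is effective.

\begin{lemma}\label{drop}
For every $\eta>0$ there is a $\delta>0$ such that, for all $\sigma$, we have $h(\sigma;x)\le1-\delta$ whenever $\min_i(t_i+\eta A_i)<x<T(\sigma)$.
\end{lemma}

\begin{proof}
Choose $i$ with $x>t_i+\eta A_i$. Then $v_i$ is nontrivial, as otherwise $T(\sigma)\le t_i$. Let $y$ be a closed point of its centre on $Y$. By \eqref{izumi}, a section with $F_\sigma(s)\ge mx$ has multiplicity at least $m\eta/C_0$ at $y$.

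Fix a multiple $c$ of $r$ and a nonzero section $e$ of $c\pi^*L-H$, and let $e_0$ bound the multiplicities of $e$. Put
\[ \rho=\min\Big\{\frac{\eta}{C_0(e_0+2)},\frac1c\Big\},\qquad j=\lfloor\rho m\rfloor. \]
The space $H^0(jH)$ has a subspace of dimension $\binom{j+n}{n}$ whose nonzero elements have multiplicity at most $j$ at $y$. Multiply it by $e^j$ and by an element of $R_{m-cj}$ that does not vanish at $\pi(y)$. The result is a subspace of $R_m$ whose nonzero elements have multiplicity at most $(e_0+1)j<m\eta/C_0$ at $y$. Hence $1-h(\sigma;x)\ge\rho^n/L^n$.
\end{proof}

\begin{lemma}\label{levels}
For all $\eta,\gamma>0$ there is an $m_0$ such that, for $m\ge m_0$, all $\sigma$ and all $x<T(\sigma)$,
\[ h_m(\sigma;x)\le h(\sigma;x)+\gamma\qquad\text{and}\qquad h_m(\sigma+\eta A;x)\ge h(\sigma;x)-\gamma. \]
\end{lemma}

\begin{proof}
Let $U_m=\{s\in R_m:F_\sigma(s)\ge mx\}$. Its dimension is at most the number of lattice points in $m\Delta^x$. This is at most $m^n|\Delta^x|+O(m^{n-1})$, uniformly over convex subsets of $\Delta$, which gives the first inequality.

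For the second put $x_i=\max\{x-t_i,0\}$, so that $x_i\le\tau A_i$ by \eqref{izumi}. Let $d$ be a multiple of $r$, and let $\cJ\subset\cO_Y$ be the asymptotic multiplier ideal of $U_\bullet$ in degree $d$. By \cite[Chapter 11]{Laz}:
\begin{itemize}
\item the base ideal of $U_{\ell d}$ lies in $\cJ^\ell$ for all $\ell$;
\item $v_i(\cJ)\ge dx_i-A_Y(v_i)$;
\item $\cO(d\pi^*L+B-H)\otimes\cJ$ is globally generated.
\end{itemize}
So $Q=H^0(\cO(d\pi^*L+B)\otimes\cJ)$ maps $Y$ birationally onto its image. The degree $g$ of the image is the volume of the moving part of $Q$ on a log resolution of $\cJ$. By the first property,
\[ g\ge d^n\,h(\sigma;x)\,L^n. \]
Multiplication by a fixed nonzero section of $c'\pi^*L-B$ embeds $Q$ in $R_{d+c'}$, where $c'$ is independent of $\sigma$, $x$ and $d$. In particular $g\le(d+c')^nL^n$. Projecting the image birationally onto a hypersurface of degree $g$, we find for $\ell\ge g$ that the span $Q^\ell$ of $\ell$-fold products satisfies
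\[ \dim Q^\ell\ge\binom{\ell+n+1}{n+1}-\binom{\ell-g+n+1}{n+1}\ge\frac{g\ell^n}{n!}-C_d\,\ell^{n-1}, \]
with $C_d$ independent of $\sigma$ and $x$.

Given $m$, take $\ell=\lfloor m/(d+c')\rfloor$, and embed $Q^\ell$ in $R_m$ by multiplying with a nonzero section. On this subspace
\[ v_i\ge\ell(dx_i-C_0A_i)\ge mx_i-\big((m-\ell d)\tau+\ell C_0\big)A_i. \]
Choose first $d$ and then $m_0$ large. For $m\ge m_0$ the right side is at least $m(x_i-\eta A_i)$, so $F_{\sigma+\eta A}\ge mx$ on the subspace. Its dimension is at least $(h(\sigma;x)-\gamma)\dim R_m$.
\end{proof}

We also use the following consequence of $v_i(s)\ge0$. If $0\le\theta\le1$ and $t_i'\ge(1-\theta)t_i+\theta\lambda$ for all $i$, then
\begin{equation}\label{mix}
S_m(v_i,t_i')\ge(1-\theta)S_m(v_i,t_i)+\theta\lambda,
\end{equation}
and likewise for $S$.

\begin{proof}[Proof of Theorem \ref{uniform}]
It is enough to prove the statement with $2\eta$ in place of $\eta$. Let $T=T(\sigma)$ and $x_0=\min_i(t_i+\eta A_i)$. If $x_0\ge T$ then both right sides are at least $T$, and we are done. Otherwise put
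\[ I=x_0+\int_{x_0}^Th(\sigma;x)\,dx .\]
By Lemma \ref{drop}, $T-I\ge\delta(T-x_0)$. Let $\theta=\min\{1/2,\eta/\tau\}$, and apply Lemma \ref{levels} with $\gamma=\theta\delta/2$. As $F_{\sigma+\eta A}\ge mx_0$ on $R_m$, integrating over $x$ gives
\begin{align*}
\max\{S(\sigma),S_m(\sigma)\}&\le I+\gamma(T-x_0),\\
\min\{S(\sigma+\eta A),S_m(\sigma+\eta A)\}&\ge I-\gamma(T-x_0).
\end{align*}
By \eqref{izumi} we have $T\le t_i+\tau A_i$, so $t_i+2\eta A_i\ge(1-\theta)(t_i+\eta A_i)+\theta T$. Hence by \eqref{mix} both $S(\sigma+2\eta A)$ and $S_m(\sigma+2\eta A)$ are at least
\[ I+\theta(T-I)-\gamma(T-x_0)\ge I+\gamma(T-x_0).\qedhere \]
\end{proof}

\section{Filtrations compatible with the trace}\label{sectrace}

Now fix $L_0,L_1,a$ and $k$. We first show that every singularity datum gives a compatible pair.

\begin{proposition}\label{upper}
Let $\sigma$ be a singularity datum. For almost all reductions and all $q$, the filtrations $F_\sigma$ of $V$ and $F_{\sigma+A}$ of $W$ are compatible, and have the same weights as over $\mathbb C$. Thus their weight is
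\[ S_{L_1,a}(\sigma+A)-S_{L_0,k}(\sigma).\]
\end{proposition}

\begin{proof}
Spread out a resolution on which the divisors defining the $v_i$ appear. The steps of the two filtrations are spaces of sections of finitely many line bundles on it, so their dimensions are unchanged in almost all reductions.

Let $v=\ord_E$. If a section $f$ of $K_X+qD$ is viewed as a rational form, then $v(f)+A(v)$ is the logarithmic order of that form along $E$ plus $qv(D)$. The same holds for sections of $K_X+D$, with $v(D)$ in place of $qv(D)$. By the coordinate formula, the logarithmic order of $\Tr f$ is at least $1/q$ times that of $f$. Hence
\[ q\,v(\Tr f)\ge v(f)-(q-1)A(v), \]
and by homogeneity this holds for every $v_i$. Since $qa=N_1a+(q-1)$ and $N_0k=q-1$, for $f=\prod w_j\prod s_l$ we obtain
\[ q\big(v_i(\Tr f)+a(t_i+A_i)\big)\ge\sum_j\big(v_i(w_j)+a(t_i+A_i)\big)+\sum_l\big(v_i(s_l)+kt_i\big). \]
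Now take the minimum over $i$.
\end{proof}

The converse says that these pairs are, up to a bounded error, the worst ones. Let $F$ be a filtration of $V$ over $\mathbb C$, with adapted basis $s_j$ and weights $f_j$. Define
\[ \varphi(v):=\frac1k\max_j\{f_j-v(s_j)\},\qquad F^\sharp(w):=\inf_v\big\{v(w)+a(\varphi(v)+A(v))\big\}, \]
where the infimum is over all valuations. As $V$ has no base points, $\varphi$ is bounded, and so $F^\sharp$ is a filtration of $W$.

\begin{proposition}\label{lower}
Suppose that the $f_j$ are integers. For almost all reductions of $X$ and the $s_j$, and all $q$, the map $\Phi$ is surjective and every $G$ compatible with $F$ satisfies
\[ \overline G\ge\overline{F^\sharp}-5a,\]
where $\overline{F^\sharp}$ is computed over $\mathbb C$.
\end{proposition}

\begin{proof}
Let $w_i$ be a basis adapted to $F^\sharp$, and put $g_i=\lfloor F^\sharp(w_i)\rfloor$. Give a monomial in the $w_i$ and $s_j$ the weight obtained by adding the corresponding $g_i$ and $f_j$. We claim that, for almost all reductions,
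\begin{equation}\label{claim}
w_i=\Tr(P_i),\quad\text{where all monomials of $P_i$ have weight at least }q(g_i-2).
\end{equation}
This gives surjectivity. It also gives the estimate, by the argument of Section \ref{secmot}. Indeed let $c=\min_i(G(w_i)-g_i)$. Compatibility gives $qG(w_i)\ge q(g_i-2)+N_1c$ for all $i$. So $(q-N_1)c\ge-2q$, and $c\ge-2qa/(q-1)\ge-4a$. Hence $G\ge F^\sharp-1-4a$. It remains to prove \eqref{claim}.\medskip

\emph{A test configuration.} Let $z$ be the coordinate on $\mathbb G_m$. The sections $\tilde w_i=z^{-g_i}w_i$ and $\tilde s_j=z^{-f_j}s_j$ embed $X\times\mathbb G_m$ in $\mathbb P(W)\times\mathbb P(V)\times\mathbb P^1$. Let $\cX$ be the closure.

By equivariant resolution there is a projective manifold $\cY$ with $\mathbb G_m$-equivariant birational morphisms $\rho\colon\cY\to\cX$ and $\nu\colon\cY\to X\times\mathbb P^1$, with the following properties. Both are isomorphisms over $U=X_{\rm reg}\times\mathbb G_m$, the complement $\cY\setminus U$ is a simple normal crossing divisor, and this complement supports an effective divisor $\Gamma$ such that $-\Gamma$ is $\rho$-ample.

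The pullbacks of the two hyperplane bundles are
\[ \cM_1=\nu^*(aL_1)-Z_1,\qquad\cM_0=\nu^*(kL_0)-Z_0. \]
Here $Z_0$ and $Z_1$ are supported on the fibres $\cY_0$ and $\cY_\infty$, with $\ord_EZ_1=\min_i\ord_E\tilde w_i$ and $\ord_EZ_0=\min_j\ord_E\tilde s_j$. Put $Z=(1-\frac1a)Z_1+\frac1kZ_0$ and
\[ \cD:=\nu^*D-Z+\ell\,\cY_\infty-\epsilon\Gamma=\big(1-\tfrac1a\big)\cM_1+\tfrac1k\cM_0+\ell\,\cY_\infty-\epsilon\Gamma. \]
For small rational $\epsilon>0$ and every integer $\ell\ge1$ this divisor is ample. Its fractional part is supported on $\cY\setminus U$.

Use $dz$ to identify the canonical class of $X\times\mathbb A^1$ with that of $X$, and let $A(E)$ be the log discrepancy of a prime divisor $E\subset\cY$ over $X\times\mathbb A^1$. For $j\in\{1,q\}$, a rational section $u$ of the Cartier divisor $K_X+jD$ is a section of $K_\cY+\lceil j\cD\rceil$ over $\mathbb A^1$ exactly when
\begin{equation}\label{member}
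\ord_Eu+A(E)>j\ord_E(Z+\epsilon\Gamma)\quad\text{for all such }E.
\end{equation}

\emph{The $\tilde w_i$ are adjoint sections.} We check \eqref{member} for $u=\tilde w_i$ and $j=1$, with $\epsilon$ small. If $E$ is horizontal it holds because $A(E)>0$ and $\ord_EZ=0$.

Suppose that $E\subset\cY_0$, and put $e=\ord_Ez$. The restriction of $e^{-1}\ord_E$ to $\mathbb C(X)$ is a valuation $v$, and $A(E)=e(1+A(v))$ by \cite[\S4]{BHJ}. We have $\ord_EZ_0=-ek\varphi(v)$ and $\ord_EZ_1\le\ord_E\tilde w_i=e(v(w_i)-g_i)$. Therefore
\[ \ord_E\tilde w_i+A(E)-\ord_EZ\ge e\Big(\frac{v(w_i)-g_i}{a}+\varphi(v)+A(v)+1\Big)\ge e, \]
because $g_i\le F^\sharp(w_i)$. So \eqref{member} holds. Taking $\ell$ large deals with $\cY_\infty$, and then $\tilde w_i\in H^0(K_\cY+\lceil\cD\rceil)$ for all $i$.\medskip

\emph{Lifting along the trace.} Since $X\times\mathbb G_m$ is normal, a fixed power of $z$ multiplies $\rho_*\cO_\cY$ into $\cO_\cX$ over $\mathbb A^1$. By Serre vanishing, when $N_0$ and $N_1$ are large every section of $\cO_\cX(N_1,N_0)$ over $\mathbb A^1$ is a polynomial in $z$, the $\tilde w_i$ and the $\tilde s_j$. Both facts, and everything above, persist in almost all reductions with the same constants. We may also assume that $p$, and hence $q$, is as large as we like.

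By Theorem \ref{hara}, $\tilde w_i=\Tr(u)$ for some $u\in H^0(K_\cY+\lceil q\cD\rceil)$. As a section of $K_X+qD$, this $u$ is regular on $U$, and hence on $X\times\mathbb G_m$. The divisor
\[ qZ-N_1Z_1-N_0Z_0=\tfrac1kZ_0-\tfrac1aZ_1 \]
does not depend on $q$. So by \eqref{member} a fixed power of $z$ multiplies $u$ into the sections of $N_1\cM_1+N_0\cM_0$ over $\mathbb A^1$. Hence there is a constant $C$, independent of $q$ and of the reduction, such that $u$ is a linear combination of terms $z^{j-\omega}P$, where $P$ is a monomial of weight $\omega$ and $j\ge-C$.

The trace of $Pz^l\,dz$ is $\Tr(P)z^{(l+1)/q-1}dz$ if $q$ divides $l+1$, and is zero otherwise. Now compare coefficients of $z^{-g_i}$ in $\tilde w_i=\Tr(u)$. Only terms with $j-\omega+1=q(1-g_i)$ contribute, and these have $\omega\ge q(g_i-1)-C$. For $q\ge C$ this proves \eqref{claim}.
\end{proof}

\section{Stability of the Frobenius point}\label{secstab}

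For $0<\varepsilon\le1$ consider the following condition on the pair $(L_0,L_1)$:
\begin{equation}\label{cond}
(1-\varepsilon)\Ent(\mu)+\|\mu\|_{L_1}\ge\|\mu\|_{L_0}\quad\text{for all divisorial measures }\mu.
\end{equation}

\begin{lemma}\label{legendre}
If \eqref{cond} holds then $S_{L_1}(\sigma+(1-\varepsilon)A)\ge S_{L_0}(\sigma)$ for all $\sigma$.
\end{lemma}

\begin{proof}
Let $(\mu_i)$ be a supergradient of the concave function $S_{L_1}$ at the point $(t_i+(1-\varepsilon)A_i)$. It is a probability vector, since $S_{L_1}$ is increasing and commutes with adding constants. By \eqref{energy},
\begin{align*}
S_{L_1}(\sigma+(1-\varepsilon)A)&=\|\mu\|_{L_1}+\sum\mu_it_i+(1-\varepsilon)\Ent(\mu)\\
&\ge\|\mu\|_{L_0}+\sum\mu_it_i\ge S_{L_0}(\sigma).\qedhere
\end{align*}
\end{proof}

Put $\tau=\tau(L_0)$ and $\theta=\min\{1/2,\varepsilon/(2\tau)\}$.

\begin{lemma}\label{sharp}
Assume \eqref{cond}. There is an $m_0$ such that, for all $a,k\ge m_0$ and every filtration $F$ of $V$ over $\mathbb C$,
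\[ \overline{F^\sharp}/a\ge\big((1-\theta)\overline F+\theta\max F\big)/k. \]
\end{lemma}

\begin{proof}
Take $m_0$ from Theorem \ref{uniform} for both $L_0$ and $L_1$, with $\eta=\varepsilon/4$. Let $\sigma=(v_i,\varphi(v_i))$ for any finite set of valuations. Then $F\le F_\sigma$ on $V$, so Theorem \ref{uniform} and Lemma \ref{legendre} give
\begin{align*}
\overline F/k\le S_{L_0,k}(\sigma)&\le S_{L_0}(\sigma+\eta A)\\
&\le S_{L_1}(\sigma+(1-3\eta)A)\le S_{L_1,a}(\sigma+(1-2\eta)A).
\end{align*}
By \eqref{izumi}, $\lambda:=\max F/k\le t_i+\tau A_i$. As $\theta\tau\le2\eta$, it follows that
\[ t_i+A_i\ge(1-\theta)\big(t_i+(1-2\eta)A_i\big)+\theta\lambda .\]
By \eqref{mix} we conclude that $S_{L_1,a}(\sigma+A)\ge(1-\theta)\overline F/k+\theta\lambda$.

It remains to pass from $F_{\sigma+A}$ to $F^\sharp$. Each subspace $\{F^\sharp\ge x\}$ of $W$ is an intersection of subspaces indexed by valuations, so finitely many of them suffice. Given $\gamma>0$, choose the $v_i$ so that this holds whenever $x-\gamma$ is a weight of $F^\sharp$. Then $F_{\sigma+A}\le F^\sharp+\gamma$ on $W$. Let $\gamma\to0$.
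\end{proof}

\begin{theorem}\label{pair}
\begin{enumerate}
\item If \eqref{cond} holds, then $(L_0,L_1)$ is stable with margin $\theta/2$.
\item If $(L_0,L_1)$ has margin $c\ge0$, then for all divisorial measures $\mu$,
\[ \Ent(\mu)+\|\mu\|_{L_1}\ge(1+c/n)\|\mu\|_{L_0}.\]
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Fix $a,k\ge m_0$ and an integer $M\ge12k\dim V/\theta$. We claim that in almost all reductions, for all $q$, for \emph{every} filtration $F$ with weights in $\{0,\dots,M\}$ and every compatible $G$,
\begin{equation}\label{net}
\overline G/a\ge\big((1-\theta)\overline F+\theta\max F\big)/k-5 .
\end{equation}
There are finitely many possible weight vectors, so fix one. Let $\mathcal B$ be the affine $\Lambda$-scheme of bases of $V$. Call an $\overline{\mathbb F}_p$-point of $\mathcal B$ bad if \eqref{net} fails there for some $q$ and $G$. If the claim is false, the closure of the bad points has an irreducible component $\mathcal Z$ that dominates $\operatorname{Spec}\Lambda$, and the bad points are dense in $\mathcal Z$.

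Embed the function field of $\mathcal Z$ in $\mathbb C$ over $\Lambda$. This gives a basis of $V$ over $\mathbb C$, to which we apply Proposition \ref{lower} and Lemma \ref{sharp}. We get a finitely generated ring $\Lambda'\subset\mathbb C$ containing $\cO(\mathcal Z)$ such that \eqref{net} holds for every reduction of $\Lambda'$. By Chevalley's theorem, all $\overline{\mathbb F}_p$-points of a dense open subset of $\mathcal Z$ lift to $\Lambda'$. None of them is bad, which is a contradiction. This proves the claim.

Now let $(F,G)$ be compatible, with $F$ not constant. After scaling and translating, its least weight is $0$ and its greatest is $M$. Round the weights of $F$ down to integers. The new filtration is still compatible with $G$, has the same maximum, and has mean at least $\overline F-1$. So \eqref{net} gives
\[ \Wt(F,G)\ge\theta\,\frac{M-\overline F}{k}-6\ge\frac\theta2\cdot\frac{M-\overline F}{k}>0, \]
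where we used $M-\overline F\ge M/\dim V$.

If $F$ is constant we may assume $F=0$. As $\Phi$ is surjective, the least weight $g$ of $G$ satisfies $qg\ge N_1g$, so $g\ge0$. Thus $\Wt(F,G)\ge0$, with strict inequality unless $G=0$. We conclude by Lemma \ref{HM}.

(2) Apply the margin to the pairs of Proposition \ref{upper} with rational $t_i$, and let $a,k\to\infty$. This gives
\[ S_{L_1}(\sigma+A)\ge S_{L_0}(\sigma)+c\big(T_{L_0}(\sigma)-S_{L_0}(\sigma)\big), \]
which extends to real $t_i$ by continuity. The left side is at most $\|\mu\|_{L_1}+\sum\mu_it_i+\Ent(\mu)$. Now take a maximizing sequence for $\|\mu\|_{L_0}$ satisfying \eqref{maxseq}.
\end{proof}

\section{K-stability and canonical metrics}\label{secK}

\begin{proof}[Proof of Theorem \ref{maingeneral}]
Let $L_0=bL$ and $L_1=bL+K_X$. Suppose that $(X,L)$ is divisorially stable with constant $c$. By Theorem \ref{BJ},
\[ (1-\varepsilon)\Ent(\mu)+\|\mu\|_{L_1}-\|\mu\|_{L_0}\ge\big((1-\varepsilon)c-\varepsilon C-o(1)\big)\|\mu\|_L. \]
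So \eqref{cond} holds for a fixed small $\varepsilon$ and all large $b$. By Theorem \ref{pair}(1) the pair is stable, and for large $b$ it has margin $\varepsilon/(4b\,\tau(L))$. This is uniform Frobenius stability.

Conversely, suppose that the pair has margin $c/b$ for all large $b$, where $c\ge0$. By Theorem \ref{pair}(2),
\[ \Ent(\mu)+\|\mu\|_{bL+K_X}-\|\mu\|_{bL}\ge\frac cn\|\mu\|_L .\]
Letting $b\to\infty$ gives divisorial stability if $c>0$. The case $c=0$, which by Lemma \ref{HM} is Frobenius semistability, gives divisorial semistability.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
The first statement follows from Theorem \ref{maingeneral} and the results of \cite{Li,BJ2,BJ3} quoted in the introduction. If $L=K_X$ then $\nabla_K\|\mu\|_L=\|\mu\|_L$. If $K_X\equiv0$ then the derivative vanishes and \eqref{convex} applies. In both cases $(X,L)$ is divisorially stable.
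\end{proof}

For Fano varieties, the freedom to vary $a$ and $k$ independently removes the need for uniformity.

\begin{proof}[Proof of Theorem \ref{mainfano}]
Let $L=-K_X$ and $b\ge2$, so that $L_0=bL$ and $L_1=(b-1)L$. If $X$ is K-stable, then by Liu--Xu--Zhuang \cite{LXZ} there is an $\varepsilon>0$ such that $S_L(v)\le(1-\varepsilon)A(v)$ for all $v$. By \eqref{convex},
\[ \|\mu\|_{L_0}-\|\mu\|_{L_1}=\|\mu\|_L\le(1-\varepsilon)\Ent(\mu), \]
so the pair is stable by Theorem \ref{pair}.

Suppose that $X$ is not K-stable. By Fujita's criterion \cite{Fuj} there is a nontrivial valuation $v$ with $A(v)\le S_L(v)$ whose filtration is finitely generated. For sufficiently divisible $m$ its total weight on $R_m$ is a polynomial in $m$. Hence
\[ e(m):=S_{L,m}(v)-S_L(v)\]
is a rational function of such $m$ that tends to zero. By Proposition \ref{upper}, the datum $(v,0)$ gives a nonconstant compatible pair of weight
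\[ A(v)-S_L(v)+(b-1)\,e((b-1)a)-b\,e(bk). \]
If $e$ vanishes identically this is at most zero. If $e$ is eventually positive it is negative for $a\gg k\gg0$. If $e$ is eventually negative it is negative for $k\gg a\gg0$. In each case $a$ and $k$ can be taken divisible by any given integer. So by Lemma \ref{HM} the pair is not stable for any $b$.
\end{proof}

\begin{remark}
The proof shows that for a Fano variety the single value $b=2$ decides K-stability.
\end{remark}

\begin{thebibliography}{99}\small
\bibitem{Ber} B. Berndtsson, Positivity of direct image bundles and convexity on the space of K\"ahler metrics, J. Differential Geom. 81 (2009).
\bibitem{BlJ} H. Blum, M. Jonsson, Thresholds, valuations, and K-stability, Adv. Math. 365 (2020).
\bibitem{BC} S. Boucksom, H. Chen, Okounkov bodies of filtered linear series, Compos. Math. 147 (2011).
\bibitem{BHJ} S. Boucksom, T. Hisamoto, M. Jonsson, Uniform K-stability, Duistermaat--Heckman measures and singularities of pairs, Ann. Inst. Fourier 67 (2017).
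\bibitem{BJ1} S. Boucksom, M. Jonsson, Global pluripotential theory over a trivially valued field, Ann. Fac. Sci. Toulouse 31 (2022).
\bibitem{BJ2} S. Boucksom, M. Jonsson, A non-Archimedean approach to K-stability, II: divisorial stability and openness, J. Reine Angew. Math. 805 (2023).
\bibitem{BJ3} S. Boucksom, M. Jonsson, On the Yau--Tian--Donaldson conjecture for weighted cscK metrics, preprint, 2025.
\bibitem{DX} T. Darvas, M. Xia, The closures of test configurations and algebraic singularity types, Adv. Math. 397 (2022).
\bibitem{DZ} T. Darvas, K. Zhang, A YTD correspondence for constant scalar curvature metrics, arXiv:2509.15173.
\bibitem{DR} R. Dervan, R. Reboulet, Arcs, stability of pairs and existence of cscK metrics, preprint, 2024.
\bibitem{Don01} S. K. Donaldson, Scalar curvature and projective embeddings, I, J. Differential Geom. 59 (2001).
\bibitem{Don02} S. K. Donaldson, Scalar curvature and stability of toric varieties, J. Differential Geom. 62 (2002).
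\bibitem{FR} J. Fine, J. Ross, A note on positivity of the CM line bundle, Int. Math. Res. Not. (2006).
\bibitem{Fuj} K. Fujita, A valuative criterion for uniform K-stability of $\mathbb Q$-Fano varieties, J. Reine Angew. Math. 751 (2019).
\bibitem{Hara} N. Hara, A characterization of rational singularities in terms of injectivity of Frobenius maps, Amer. J. Math. 120 (1998).
\bibitem{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.
\bibitem{Li} C. Li, Geodesic rays and stability in the cscK problem, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).
\bibitem{Liu} J. Liu, Disproof of the Yau--Tian--Donaldson conjecture, arXiv:2608.19301.
\bibitem{LXZ} Y. Liu, C. Xu, Z. Zhuang, Finite generation for valuations computing stability thresholds and applications to K-stability, Ann. of Math. 196 (2022).
\bibitem{Mum} D. Mumford, Stability of projective varieties, Enseign. Math. 23 (1977).
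\bibitem{MFK} D. Mumford, J. Fogarty, F. Kirwan, \emph{Geometric invariant theory}, 3rd ed., Springer, 1994.
\bibitem{NV} Normalized volumes and reduction modulo primes, arXiv:2612.24832.
\bibitem{Oda} Y. Odaka, The Calabi conjecture and K-stability, Int. Math. Res. Not. (2012).
\bibitem{Ok} S. Okawa, Extensions of two Chow stability criteria to positive characteristics, Michigan Math. J. 60 (2011).
\bibitem{Pan} S. Pande, A Frobenius version of Tian's alpha-invariant, preprint, 2023.
\bibitem{Pat} Zs. Patakfalvi, Semi-positivity in positive characteristics, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).
\bibitem{Paul} S. T. Paul, Hyperdiscriminant polytopes, Chow polytopes, and Mabuchi energy asymptotics, Ann. of Math. 175 (2012).
\bibitem{RWN} J. Ross, D. Witt Nystr\"om, Analytic test configurations and geodesic rays, J. Symplectic Geom. 12 (2014).
\bibitem{Tian} G. Tian, K\"ahler--Einstein metrics with positive scalar curvature, Invent. Math. 130 (1997).
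\bibitem{Tru} A. Trusiani, A solution to the Yau--Tian--Donaldson conjecture through special Fujita approximations, arXiv:2605.30063.
\bibitem{WX} X. Wang, C. Xu, Nonexistence of asymptotic GIT compactification, Duke Math. J. 163 (2014).
\bibitem{Yau} S.-T. Yau, Open problems in geometry, Proc. Sympos. Pure Math. 54 (1993).
\end{thebibliography}

\end{document}
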